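\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.8]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\step}[1]{\emph{\underline{#1}}\,:}
\DeclareMathOperator{\artanh}{artanh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mresult}[theorem]{Main Result}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title{Uniqueness and stability of steady vortices in a shear flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the steady vortices of a planar ideal fluid that are embedded in Couette flow,
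rotate in the same sense as that flow, and have a nondecreasing and log-concave vorticity
function. Such a vortex exists if and only if its circulation lies in an explicit interval.
It is then unique up to translation, is the only energy maximizer among its rearrangements,
and is orbitally stable. No smallness, concentration, or symmetry is assumed, and the results
extend to monotone zonal currents over topography. The proof cuts the vortex into horizontal
segments and exploits that the logarithmic interaction of two segments is convex in the
logarithms of their lengths and their distance. An example shows that uniqueness can fail
without log-concavity.
\end{abstract}

\noindent
\begin{minipage}[t]{0.15\textwidth}Keywords:\end{minipage}%
\begin{minipage}[t]{0.8\textwidth}
\emph{steady Euler flows}, \emph{Couette flow}, \emph{Kelvin's variational principle},\\
\emph{logarithmic interaction energy}, \emph{orbital stability}
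\end{minipage}

\medskip\noindent
\begin{minipage}[t]{0.15\textwidth}MSC (2020):\end{minipage}%
\begin{minipage}[t]{0.8\textwidth}76B47, 35Q31, 35A02, 45G10\end{minipage}

\setcounter{tocdepth}{1}
{\scriptsize\tableofcontents}

\section{Introduction}\label{sect:intro}

Long-lived vortices in planetary atmospheres and rotating tanks are usually surrounded by a
sheared current. The current stretches the vortex, the induced velocity of the vortex resists
the stretching, and the resulting equilibrium is not circular. It is natural to ask whether
this balance determines the vortex.

The basic model is the transport equation
\begin{align}\label{Eqn:Euler}
\partial_t\om+\partial_y\Psi\,\partial_x\om-\partial_x\Psi\,\partial_y\om=0\,,\qquad
\Psi=G\ast\om-q(y)-k\,,\qquad G(X)=-\frac{1}{2\pi}\log|X|
\end{align}
for a vorticity anomaly $\om\geq0$ that depends on $X=(x,y)\in\R^2$. Here $(-q'(y),0)$ is the
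background velocity and $k$ is a constant. A steady vortex is a solution to
\begin{align}\label{Eqn:Steady}
\om=f\big(G\ast\om-q(y)-k\big)\,,\qquad \int_{\R^2}\om\dd X=\Ga\,,
\end{align}
where the vorticity function $f$ and the circulation $\Ga>0$ are given, while $\om$ and $k$
are unknown. In this paper we determine the solution set of \eqref{Eqn:Steady} for all
nondecreasing and log-concave $f$ and all $\Ga$. We first describe where the problem comes from
and what is known about it.

\paragraph{Vortices in zonal currents}
For $q(y)=\frac12\gamma y^2$ with $\gamma>0$, the system \eqref{Eqn:Euler} is the
incompressible Euler equation for the total vorticity $\gamma+\om$. It thus describes localized
perturbations of Couette flow of arbitrary size. For other $q$ it is the barotropic
quasi-geostrophic equation over the zonal topography $-q''$, with a background current of uniform
potential vorticity. Models of this kind have been used for Jupiter's Great Red Spot, see
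\cite{Mar90}. If $q$ is quadratic and $f$ is a multiple of the Heaviside function, then
\eqref{Eqn:Steady} is solved by the elliptical patches of \cite{MS71,Kid81}. For general $f$
there is no explicit formula.

\paragraph{Variational and statistical theories}
Kelvin's principle constructs steady flows by maximizing the conserved energy
\begin{align*}
\calH(\om):=\frac12\int\om\,(G\ast\om)\dd X-\int q\,\om\dd X
\end{align*}
over the rearrangements of a given function. For Couette flow this was carried out by Nycander
\cite{Nyc95}, and the existence theory was developed further in \cite{WM99,BE99,Ema00}. The
problem is not concave, and compactness arguments produce a set of maximizers without telling how
large it is. This matters for the dynamics, because the variational method yields the stability of
an isolated maximizer \cite{Bur05} or else only that of the whole set \cite{BNL13}.

Equation \eqref{Eqn:Steady} also governs the statistical equilibria of two-dimensional turbulence
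at negative temperature. Point vortices lead to $f(t)=e^{\beta t}$, and the two-level theory of
Miller, Robert, and Sommeria \cite{MWC92,RS91} leads to $f(t)=\om_*/(1+e^{-\beta t})$. In that
context, uniqueness rules out metastable states and the coexistence of phases.

\paragraph{Known results and open questions}
Uniqueness theorems for noncircular vortices typically rely on a small parameter or on a special
nonlinearity. Concentrated vortices in bounded domains are locally unique \cite{CGPY19,CYZ20}.
For exponential $f$ there are global results \cite{Suz92,BJL18}, but they rest on Bol's
inequality and require a weight with subharmonic logarithm, whereas the weight $e^{-\beta q}$ in
\eqref{Eqn:Steady} has the opposite property. Recent progress includes the uniqueness for the
Lane--Emden equation in convex planar domains \cite{BCDT26,CLPZZ26}, finiteness theorems for
maximizing patches in bounded domains \cite{CWW26}, and uniqueness results for traveling dipoles
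\cite{AJQZ26}. None of these covers \eqref{Eqn:Steady}.

Without the term $q$, equation \eqref{Eqn:Steady} describes the equilibria of an
aggregation-diffusion model. These are radial \cite{CHVY19}, and the uniqueness proofs in
\cite{CC12,CCH21,DYY22} work with radial or one-dimensional densities. The shear destroys the
rotational symmetry and, in general, the scaling symmetry as well. To our knowledge, global
uniqueness for \eqref{Eqn:Steady} has been open even for Couette flow with $f(t)=t_+$, and even
within the class of energy maximizers.

\paragraph{Assumptions and results}
Except where we say otherwise, we work under the following hypotheses.

\begin{assumption}[background flow and vorticity function]\label{Ass}
The function $q\in C^1(\R)$ is strictly convex with $q(0)=q'(0)=0$. The function
$f:\R\to[0,\infty)$ is nondecreasing, left-continuous, and not constant, and
$\log f:\R\to[-\infty,\infty)$ is concave.
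\end{assumption}

\noindent The asymptotic slopes
\begin{align*}
\beta_-:=\lim_{t\to-\infty}\frac{\log f(t)}{t}\in(0,\infty]\,,\qquad
\beta_+:=\lim_{t\to+\infty}\frac{\log f(t)}{t}\in[0,\infty)
\end{align*}
exist and satisfy $\beta_+\leq\beta_-$. The Heaviside function, all powers $t_+^p$ with $p>0$,
and their truncations $\min\{t_+^p,1\}$ are admissible with $(\beta_-,\beta_+)=(\infty,0)$. The
two statistical laws above are admissible with $(\beta,\beta)$ and $(\beta,0)$, respectively.

We write $\log_\pm:=\max\{\pm\log,0\}$ and seek solutions in
\begin{align*}
\calV:=\Big\{\om\in L^\infty(\R^2)\;:\;\om\geq0\,,\quad
\int\big(1+\log_+|x|+q(y)\big)\,\om\dd X<\infty\Big\}\,.
\end{align*}
The subcone of all $\om\in\calV$ that are even in $x$ and nonincreasing in $|x|$ is called
$\calU$, and an index $\Ga$ prescribes the circulation. Finally we set
\begin{align*}
F(t):=\int_{-\infty}^tf\,,\qquad \Phi(h):=\sup_{t\in\R}\big(th-F(t)\big)\,,\qquad
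\calE(\om):=\int\Phi(\om)\dd X-\calH(\om)\,.
\end{align*}

\begin{mresult}[classification and stability of steady vortices]\label{Main}\quad
\begin{enumerate}
\item Equation \eqref{Eqn:Steady} has a solution $\om\in\calV$ if and only if
\begin{align}\label{Eqn:Range}
\frac{4\pi}{\beta_-}<\Ga<\frac{8\pi}{\beta_+}\,,
\end{align}
where $1/\infty=0$ and $1/0=\infty$. In this case, the solutions are precisely the horizontal
translates of a single function $\om_\Ga\in\calU$.
\item Up to horizontal translations, $\om_\Ga$ is the only minimizer of $\calE$ in $\calV_\Ga$
and the only maximizer of $\calH$ among its rearrangements in $\calV$.
\item The vortex $\om_\Ga$ is orbitally stable.
\item Uniqueness fails for some nondecreasing $f$ that is not log-concave.
\end{enumerate}
\end{mresult}

The first two parts are contained in Proposition \ref{Prop:ExUni}. The third is made precise in
Proposition \ref{Prop:Stab} and the fourth in Proposition \ref{Prop:Counter}. For Kelvin's
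principle we thus obtain uniqueness in every rearrangement class that contains a steady vortex
with log-concave $f$. We do not decide whether the maximizer is unique in all other classes.

\paragraph{Proof strategy and plan of the paper}
Every solution turns out to be a translate of an element of $\calU$. Each $\om\in\calU$ is a
superposition of uniformly charged segments $[-a,a]\times\{Y\}$, which we label by two mass
coordinates. The central observation is Proposition \ref{Prop:Convex}: the interaction of two
segments with half-lengths $a$, $b$ and distance $s$ is a convex function of
$(\log s,\log a,\log b)$. Indeed, its Hessian has negative off-diagonal entries and the positive
null vector $(1,1,1)$.

We then compare a solution with a competitor segment by segment. If $\alpha$ and $\eta$ denote
the logarithms of the horizontal and the vertical stretching factor, each of the three parts of
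$\calE$ changes by at least a linear functional of $(\alpha,\eta)$. The balance of forces in the
steady vortex says that these three functionals add up to zero.

Several ingredients are borrowed. The combination of Jensen's inequality with an integrated
equilibrium condition is due to Calvez and Carrillo \cite{CC12}. The labeling of level sets by
the mass below them is the height function of Delgadino, Yan, and Yao \cite{DYY22}. We apply the
first device across the stream and the second along it, and couple them in the triangular manner
of Knothe \cite{Kno57}. Our symmetry proof is an infinitesimal form of the continuous Steiner
symmetrization in \cite{CHVY19,GPSY21}, and our compactness proof uses one step of an iteration
of the type introduced in \cite{ET88}.

The convexity result is proven in \S\ref{sect:seg}, the comparison argument is the subject of
\S\ref{sect:uni}, and \S\ref{sect:ex} deals with existence and stability. The appendix contains
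the counterexample.

\section{Logarithmic interaction of horizontal segments}\label{sect:seg}

We begin with some elementary facts. Put $f_\infty:=\sup f$ and $g(h):=\inf\{t:f(t)>h\}$ for
$h>0$. Then $g$ is finite precisely on $(0,f_\infty)$, and we have
\begin{align}\label{Eqn:g}
f(t)>h\iff t>g(h)\,,\qquad \Phi(h)=\int_0^hg\,,\qquad
F(t)=\int_0^{f_\infty}\big(t-g(h)\big)_+\dd h\,.
\end{align}
The set $\{(t,z):z<\log f(t)\}$ is convex by Assumption \ref{Ass}, so $z\mapsto g(e^z)$ is
convex. In particular, $g$ is locally Lipschitz on $(0,f_\infty)$ and satisfies
\begin{align}\label{Eqn:gConvex}
g(H)-g(h)\geq h\,g'(h)\log(H/h)\qquad\text{for all $H>0$ and almost all $h\in(0,f_\infty)$}\,.
\end{align}
Moreover, there exist $\beta>0$ and $C>0$ with
\begin{align}\label{Eqn:Exp}
f(t)\leq Ce^{\beta t}\quad\text{for all }t\,,\qquad\text{and hence}\qquad
\Phi(h)\geq\beta^{-1}(h\log h-Ch)\,.
\end{align}
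In fact, every $\beta\in(\beta_+,\beta_-)$ will do, and if $\beta_+=\beta_-$ then $\log f$ is
affine and we take this common value. Young's inequality provides
\begin{align}\label{Eqn:Young}
hz\leq h\log_+h+e^z\,,\qquad h\log_-h\leq hz+e^{-z}\qquad\text{for }h,z\geq0\,.
\end{align}
Since $q$ grows at least linearly, the choice $z=2\log_+|x|+q(y)$ shows that $\om\log_-\om$ is
integrable for $\om\in\calV$. Thus $\calE$ is well defined on $\calV$ with values in
$(-\infty,\infty]$. For $0\neq\om\in\calV$, the function $\psi:=G\ast\om$ is continuously
differentiable, has a bounded gradient, and tends to $-\infty$ as $|X|\to\infty$. If $\om$
solves \eqref{Eqn:Steady}, we always choose the representative $\om=f(\Psi)$, and
$\Phi(\om)=\om\Psi-F(\Psi)\leq\om\sup\Psi$ implies $\calE(\om)<\infty$.

\paragraph{Convexity result}
For $s,a,b>0$ we define
\begin{align*}
K(s,a,b):=\frac1{4ab}\int_{-a}^{a}\int_{-b}^{b}\ell(x-\hat x)\dd\hat x\dd x\,,\qquad
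\ell(z):=\tfrac12\log(s^2+z^2)\,,
\end{align*}
and abbreviate $D_s:=s\partial_s$, $D_a:=a\partial_a$, $D_b:=b\partial_b$. We use repeatedly that
if $j$ is continuous, even, and strictly decreasing in $|z|$, then
\begin{align}\label{Eqn:Unimodal}
\frac{\mathrm{d}}{\mathrm{d}x}\int_{-b}^bj(x-\hat x)\dd\hat x=j(x+b)-j(x-b)<0
\qquad\text{for }x>0\,.
\end{align}
This is the sign condition behind the invariance of even and unimodal functions under
convolution, see for instance \cite[\S2]{HM20}. By the layer cake formula it yields
\begin{align}\label{Eqn:Mono}
\partial_x\psi(x,y)<0\qquad\text{for }x>0\text{ and }0\neq\om\in\calU\,.
\end{align}

\begin{proposition}[convexity in logarithmic variables]\label{Prop:Convex}
The derivatives $D_sK$, $D_aK$, $D_bK$ are positive and add up to $1$. For all
$\lambda,\alpha,\hat\alpha\in\R$ we have
\begin{align}\label{Eqn:Tangent}
K\big(e^\lambda s,e^\alpha a,e^{\hat\alpha}b\big)-K(s,a,b)\geq
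\big(\lambda\,D_sK+\alpha\,D_aK+\hat\alpha\,D_bK\big)(s,a,b)\,,
\end{align}
and equality holds only for $\lambda=\alpha=\hat\alpha$.
\end{proposition}

\begin{proof}
\step{First derivatives}
The function $K$ is smooth with $K(cs,ca,cb)=K(s,a,b)+\log c$, so the three derivatives add up to
$1$. We have
\begin{align}\label{Eqn:DsK}
D_sK=\frac1{4ab}\int_{-a}^{a}\int_{-b}^{b}\frac{s^2}{s^2+(x-\hat x)^2}\dd\hat x\dd x>0\,.
\end{align}
By \eqref{Eqn:Unimodal}, $K$ is the mean value over $[-a,a]$ of an even function that increases
strictly in $|x|$. This gives $D_aK>0$, and $D_bK>0$ follows by symmetry.

\step{Mixed derivatives}
In the same way, \eqref{Eqn:DsK} is the mean value over $[-a,a]$ of an even function that
decreases strictly in $|x|$. Hence $D_aD_sK<0$, and likewise $D_bD_sK<0$. To compute $D_aD_bK$,
let $W$ be an even function with $W''=\ell$ and put $\ell_\pm:=\ell(a\pm b)$. Then
$M:=abK=\frac12\big(W(a+b)-W(a-b)\big)$, and therefore
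\begin{align*}
ab\,D_aD_bK=ab\,\partial_a\partial_bM-a\,\partial_aM-b\,\partial_bM+M
=\frac{ab}2(\ell_++\ell_-)+\frac12\Big[W(z)-zW'(z)\Big]_{z=a-b}^{z=a+b}\,.
\end{align*}
The functions $W-zW'$ and $\frac14z^2-\frac12(s^2+z^2)\,\ell$ have the same derivative
$-z\ell$. With $\Sigma:=s^2+a^2+b^2$, the right-hand side thus equals
$\frac12ab-\frac14\Sigma\,(\ell_+-\ell_-)$, and we arrive at
\begin{align*}
D_aD_bK=\frac12\Big(1-\frac{\artanh\tau}{\tau}\Big)<0\,,\qquad
\tau:=\frac{2ab}{\Sigma}\in(0,1)\,.
\end{align*}

\step{Conclusion}
Let $(K_{ij})$ be the Hessian of $K$ with respect to $(\log s,\log a,\log b)$. Its rows add up to
zero by the first step, and its off-diagonal entries are negative by the second. Its quadratic
form is hence $\sum_{i<j}|K_{ij}|\,(\xi_i-\xi_j)^2$, and Taylor's formula proves the claim.
\end{proof}

\paragraph{Mass coordinates}
Let $\om\in\calU_\Ga$. We denote by $A(y,h)$ the half-length of the interval
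$\{x:\om(x,y)>h\}$ and define
\begin{align*}
\rho(y):=\int_\R\om(x,y)\dd x\,,\qquad m:=\frac1\Ga\int_{-\infty}^y\rho\,,\qquad
\si:=\frac1{\rho(y)}\int_0^h2A(y,\hat h)\dd\hat h\,.
\end{align*}
The map $(y,h)\mapsto(m,\si)$ transports the measure $2A\dd h\dd y$ to $\Ga\dd m\dd\si$ on the
unit square $\square:=(0,1)^2$ and is invertible up to null sets of these measures. We write its
inverse as $\big(Y(m),h(m,\si)\big)$ and set $r:=\rho(Y)$ and $a:=A(Y,h)$. The function $Y$ is
strictly increasing but may have jumps, $a$ is positive and nonincreasing in $\si$, and
\begin{align}\label{Eqn:Coord}
Y'(m)=\frac{\Ga}{r(m)}\,,\qquad h(m,\si)=r(m)\int_0^\si\frac{\mathrm{d}\hat\si}{2a(m,\hat\si)}
\end{align}
hold for almost all $m$. The measure $\om\dd X$ is $\Ga$ times the average over $\square$ of the
uniform probability measures on $[-a,a]\times\{Y\}$. In particular, $Y$ and $a$ determine $\om$,
and
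\begin{align}\label{Eqn:Energy}
\calE(\om)=\Ga\int_\square g(h)+\Ga\int_\square q(Y)
+\frac{\Ga^2}{4\pi}\int_\square\int_\square K\big(|Y-\hat Y|,a,\hat a\big)\,.
\end{align}
Here and below, a hat indicates evaluation at the second integration variable.

\begin{lemma}[integrability of the logarithmic variables]\label{Lem:Int}
For every $\om\in\calU_\Ga$, the functions $\log a$ and $\log r$ belong to $L^1(\square)$.
\end{lemma}

\begin{proof}
The mean value of $\log_+|x|$ over $[-a,a]$ is at least $\log_+a-1$, so $\log_+a$ is integrable.
By \eqref{Eqn:Young} we have $\int\rho\log_-\rho\leq\int q\rho+\int e^{-q}$, so $\log_-r$ is
integrable. By \eqref{Eqn:Coord} we have $\int_\square r/(2a)\leq\|\om\|_\infty$, so
$\log_+(r/a)$ is integrable. It remains to note that $\log_+r\leq\log_+a+\log_+(r/a)$ and
$\log_-a\leq\log_-r+\log_+(r/a)$.
\end{proof}

\paragraph{Symmetrization}
We need the strict form of Riesz's rearrangement inequality
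\cite[Theorems 3.7 and 3.9]{LL01}. If $u,v\in L^1(\R)$ are nonnegative and nontrivial and $j$ is
a Gaussian, then $\iint u(x)\,j(x-\hat x)\,v(\hat x)$ does not decrease when $u$ and $v$ are
replaced by their symmetric decreasing rearrangements. It increases strictly unless $u$ and $v$
are translates of these rearrangements by one and the same shift.

\begin{lemma}[Steiner symmetrization]\label{Lem:Steiner}
Let $\om\in\calV_\Ga$ satisfy $\calE(\om)<\infty$, and let $\om^\sharp\in\calU_\Ga$ be its
symmetric decreasing rearrangement with respect to $x$. Then $\calE(\om^\sharp)\leq\calE(\om)$,
and equality implies that $\om$ is a horizontal translate of $\om^\sharp$.
\end{lemma}

\begin{proof}
The integrals of $\Phi(\om)$ and $q\om$ do not change. In the remaining term we insert
\begin{align}\label{Eqn:Frullani}
G(X)=\frac1{4\pi}\int_0^\infty\big(e^{-t|X|^2}-e^{-t}\big)\frac{\mathrm{d}t}{t}
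\end{align}
and apply the quoted result to each pair of horizontal lines.
\end{proof}

\section{Steady vortices as global minimizers}\label{sect:uni}

In this section we suppose that a solution to \eqref{Eqn:Steady} is given. We first extract two
consequences of the equation and show afterwards that they force the solution to minimize $\calE$.

\paragraph{Symmetry and balance of forces}
The horizontal forces determine the symmetry.

\begin{lemma}[symmetry of solutions]\label{Lem:Sym}
Every solution $\om\in\calV$ to \eqref{Eqn:Steady} is a horizontal translate of an element of
$\calU$.
\end{lemma}

\begin{proof}
For $0<h<f_\infty$, the set $\{\om>h\}=\{\Psi>g(h)\}$ is open and bounded. For $(X,h)$ in the
subgraph $\mathcal{S}:=\{0<h<\om(X)\}$, let $J$ be the component of the horizontal section
$\{\om(\cdot,y)>h\}$ that contains $x$, and let $c(X,h)$ be its midpoint. The endpoints of $J$ are
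semicontinuous in $(X,h)$, so $c$ is measurable. Since $\Psi=g(h)$ at both endpoints, we have
$\int_J\partial_x\psi\dd x=0$ and thus $\int_{\mathcal S}\arctan(c)\,\partial_x\psi\dd X\dd h=0$.
We insert the integral formula for $\partial_x\psi$ and symmetrize to obtain the absolutely
convergent identity
\begin{align}\label{Eqn:Sym}
\int_{\mathcal S}\int_{\mathcal S}\big(\arctan c-\arctan\hat c\big)\,
\frac{x-\hat x}{|X-\hat X|^2}=0\,.
\end{align}
For two components $J$ and $\hat J$ at vertical distance $s>0$, and with $d:=c-\hat c$, we have
\begin{align*}
\int_J\int_{\hat J}\frac{x-\hat x}{s^2+(x-\hat x)^2}\dd\hat x\dd x
=\int_0^\infty\frac{z}{s^2+z^2}\,\big(\chi(z-d)-\chi(z+d)\big)\dd z\,,
\end{align*}
where $\chi$ is the convolution of the indicator functions of the two centered intervals. Since
$\chi$ is even, nonincreasing in $|z|$, and compactly supported, this expression has the strict
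sign of $d$. Therefore \eqref{Eqn:Sym} forces $c$ to be constant almost everywhere, and almost
every nonempty section is a single interval with this midpoint.
\end{proof}

For a solution $\om\in\calU_\Ga$ we now define
\begin{align*}
P(y):=\int_\R F\big(\Psi(x,y)\big)\dd x\,,\qquad
N(y):=\frac{\Ga^2}{2\pi}\iint_{\{Y>y>\hat Y\}}\partial_sK\big(Y-\hat Y,a,\hat a\big)\,,\qquad
B(y):=\int_y^\infty q'\rho\,.
\end{align*}
If one regards $\om$ as the density of a self-attracting gas, then $P$ is the pressure force on a
horizontal line, $N$ is the attraction across that line, and $B$ is the weight of the gas above
it. We also need
\begin{align}\label{Eqn:p}
p(m,\si):=\frac{\Ga}{2\pi}\int_\square D_aK\big(|Y-\hat Y|,a,\hat a\big)\dd\hat m\dd\hat\si\,,
\end{align}
which satisfies $0<p<\Ga/(2\pi)$ by Proposition \ref{Prop:Convex}. Finally, $I$ denotes the
smallest open interval outside of which $\rho$ vanishes almost everywhere.

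\begin{lemma}[balance of forces]\label{Lem:Force}
Let $\om\in\calU_\Ga$ solve \eqref{Eqn:Steady}. Then we have
\begin{align}\label{Eqn:Hor}
\int_\R\big(\Psi(x,Y)-g(h)\big)_+\dd x=2a\,p\,,\qquad P(Y)=r\int_0^1p\dd\si
\end{align}
almost everywhere. Moreover, $q'\rho$ is integrable with $\int q'\rho=0$, and
\begin{align}\label{Eqn:Ver}
N+B=P\leq\frac{\Ga}{2\pi}\,\rho\,,\qquad B\geq0\,.
\end{align}
The function $N$ is continuous, both $N$ and $\rho$ are positive on $I$, and $0\in I$. Finally,
$\Ga$ satisfies \eqref{Eqn:Range}.
\end{lemma}

\begin{proof}
\step{Horizontal balance}
For all $y$ and $b>0$ we have
\begin{align*}
\frac1b\int_0^b\psi(x,y)\dd x=-\frac{\Ga}{2\pi}\int_\square K\big(|y-\hat Y|,b,\hat a\big)\,.
\end{align*}
Applying $-b\,\partial_b$ we find that $b^{-1}\int_0^b\psi(x,y)\dd x-\psi(b,y)$ lies between $0$
and $\Ga/(2\pi)$ and equals $p$ for $(y,b)=(Y,a)$. Since
$\{\Psi(\cdot,Y)>g(h)\}=(-a,a)$ and $\Psi(a,Y)=g(h)$, this is the first identity in
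\eqref{Eqn:Hor}. Integration with respect to $h$ and \eqref{Eqn:g} give the second one, as well
as $P\leq\Ga\rho/(2\pi)$. In particular, $P$ is integrable.

\step{Vertical balance}
The chain rule $\partial_yF(\Psi)=\om\,(\partial_y\psi-q')$ implies
\begin{align*}
P(y_2)-P(y_1)=\int_{y_1}^{y_2}\int_\R\om\,\partial_y\psi\dd x\dd y-\int_{y_1}^{y_2}q'\rho\dd y\,.
\end{align*}
Here $\om\,\partial_y\psi$ is integrable, $P$ is nonnegative, and $q'$ has the sign of $y$. It
follows that $q'\rho$ is integrable and that $P$ has limits at $\pm\infty$, which must vanish. By
the antisymmetry of $\partial_yG$ we have
\begin{align*}
-\int_{y_1}^\infty\int_\R\om\,\partial_y\psi\dd x\dd y
=\frac1{2\pi}\iint_{\{y>y_1>\hat y\}}\frac{y-\hat y}{|X-\hat X|^2}\,\om\,\hat\om\dd X\dd\hat X
=N(y_1)
\end{align*}
and $\int\om\,\partial_y\psi\dd X=0$. This proves $P=N+B$ and $\int q'\rho=0$, and the latter
gives $B\geq0$ and $0\in I$. The last display also shows that $N$ is continuous and positive on
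$I$, so $\rho$ is positive there by \eqref{Eqn:Ver}.

\step{Bounds for the circulation}
From \eqref{Eqn:p}, \eqref{Eqn:Hor}, and the definition of $N$ we infer
\begin{align*}
\int P\dd y=\frac{\Ga^2}{4\pi}\int_\square\int_\square(D_aK+D_bK)\,,\qquad
\int N\dd y=\frac{\Ga^2}{4\pi}\int_\square\int_\square D_sK\,,
\end{align*}
and these two numbers add up to $\Ga^2/(4\pi)$. Since $\int N>0$ and
$\int(P-N)=\int B=\int yq'\rho>0$, we get
\begin{align*}
\frac{\Ga^2}{8\pi}<\int F(\Psi)\dd X<\frac{\Ga^2}{4\pi}\,.
\end{align*}
All slopes of $\log f$ lie between $\beta_+$ and $\beta_-$, whence $F\geq f/\beta_-$ and
$\beta_+F\leq f$. Together with $\int f(\Psi)\dd X=\Ga$ this yields \eqref{Eqn:Range}.
\end{proof}

\paragraph{Comparison argument}
The next result is the core of the paper.

\begin{proposition}[every solution is a strict global minimizer]\label{Prop:Min}
Let $\om_0\in\calU_\Ga$ solve \eqref{Eqn:Steady}. Then $\calE(\om_1)>\calE(\om_0)$ holds for
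all $\om_1\in\calU_\Ga$ with $\om_1\neq\om_0$.
\end{proposition}

\begin{proof}
\step{Stretching factors}
We may assume $\calE(\om_1)<\infty$, which implies $\om_1\leq f_\infty$. Let $Y_j,h_j,r_j,a_j$ be
the functions associated with $\om_j$ in \S\ref{sect:seg}. The symbols $\Psi$, $A$, $\rho$, $p$,
$P$, $N$, $B$, $I$ refer to $\om_0$. By Lemma \ref{Lem:Int}, both
\begin{align*}
\alpha:=\log(a_1/a_0)\,,\qquad\eta:=\log(r_0/r_1)
\end{align*}
are integrable over $\square$. Since $\rho>0$ on $I$, the map $Y_0:(0,1)\to I$ is a
homeomorphism that preserves null sets in both directions, and we also regard $\eta$ as a function
of $y=Y_0(m)$. Then $\int_I\rho\,|\eta|\dd y<\infty$, so $P\eta$, $N\eta$, and $B\eta$ are
integrable by \eqref{Eqn:Ver}. In particular, $\eta$ is locally integrable on $I$. The increasing
map $T:=Y_1\circ Y_0^{-1}$ satisfies $T'=e^\eta$ almost everywhere by \eqref{Eqn:Coord}, and thus
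\begin{align}\label{Eqn:T}
T(y)-T(\hat y)\geq\int_{\hat y}^ye^\eta\qquad\text{for }\hat y<y\text{ in }I\,.
\end{align}
We now estimate the three terms in \eqref{Eqn:Energy} separately.

\step{Background term}
The convexity of $q$ and $\int q'\rho=0$ give
\begin{align}\label{Eqn:Back0}
\int q\,(\om_1-\om_0)\dd X=\int_I\big(q(T)-q\big)\,\rho\dd y
\geq\int_Iq'(y)\,\big(T(y)-T(0)-y\big)\,\rho(y)\dd y\,.
\end{align}
By \eqref{Eqn:T} we have $q'(y)\big(T(y)-T(0)\big)\geq q'(y)\int_0^ye^\eta\geq0$ for either sign
of $y$. Tonelli's theorem and $\int yq'\rho=\int B<\infty$ therefore imply
\begin{align}\label{Eqn:Back}
\int q\,(\om_1-\om_0)\dd X\geq\int_IB\,(e^\eta-1)\dd y\geq\int_IB\,\eta\dd y\,.
\end{align}

\step{Interaction term}
Consider two points of $\square$ with $m>\hat m$ and put $s_j:=Y_j(m)-Y_j(\hat m)$. Jensen's
inequality and \eqref{Eqn:T} provide
\begin{align*}
\lambda:=\log\frac{s_1}{s_0}\geq\frac1{s_0}\int_{\hat Y_0}^{Y_0}\eta\dd y\,.
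\end{align*}
Since $D_sK>0$, we deduce from \eqref{Eqn:Tangent} that
\begin{align}\label{Eqn:Pair}
K(s_1,a_1,\hat a_1)-K(s_0,a_0,\hat a_0)\geq
\partial_sK\int_{\hat Y_0}^{Y_0}\eta\dd y+\alpha\,D_aK+\hat\alpha\,D_bK\,,
\end{align}
where the derivatives are evaluated at $(s_0,a_0,\hat a_0)$. We multiply by $\Ga^2/(2\pi)$ and
integrate over $\{m>\hat m\}$. All integrals converge absolutely, and the definitions of $N$ and
$p$ yield
\begin{align}\label{Eqn:Inter}
-\frac12\int\om_1\,(G\ast\om_1)\dd X+\frac12\int\om_0\,(G\ast\om_0)\dd X
\geq\int_IN\,\eta\dd y+\Ga\int_\square p\,\alpha\,.
\end{align}

\step{Local term}
We claim that
\begin{align}\label{Eqn:Slice}
\int_0^1\big(g(h_1)-g(h_0)\big)\dd\si\geq-\int_0^1p\,(\alpha+\eta)\dd\si
\end{align}
holds for almost every $m$. We fix $m$ such that all integrands are integrable, put $y:=Y_0(m)$
and $\bar h:=\om_0(0,y)$, and use $h=h_0(m,\si)\in(0,\bar h)$ as the independent variable, so
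that $r_0\dd\si=2A(y,h)\dd h$. Define $H$ by $H(h_0(m,\si))=h_1(m,\si)$. Then \eqref{Eqn:Coord}
gives $H(h)=\int_0^he^{-\alpha-\eta}$, and Jensen's inequality shows
\begin{align}\label{Eqn:Z}
Z(h):=-\int_0^h(\alpha+\eta)\dd\hat h\leq h\log\frac{H(h)}{h}\,.
\end{align}
Let $L(t)$ be the length of $\{x:\Psi(x,y)>t\}$. The first identity in \eqref{Eqn:Hor} says
$\int_{g(h)}^\infty L\dd t=2Ap$. By Fubini's theorem and \eqref{Eqn:g} we therefore have, with
absolute convergence,
\begin{align}\label{Eqn:Fub}
-r_0\int_0^1p\,(\alpha+\eta)\dd\si
=-\int_0^{\bar h}(\alpha+\eta)\int_{g(h)}^\infty L(t)\dd t\dd h
=\int_{\{L>0\}}L(t)\,Z\big(f(t)\big)\dd t\,.
\end{align}
Let $t_-\leq t_+$ be the infimum and the supremum of $g$ on $(0,f_\infty)$. For $t\leq t_-$ we
have $f(t)=0$, and the last integrand vanishes. For $t>t_+$ with $L(t)>0$ we have
$f(t)=f_\infty=\bar h$. Since $H\leq\|\om_1\|_\infty\leq f_\infty$, the integrand is then
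nonpositive by \eqref{Eqn:Z}. On $(t_-,t_+)$ we substitute $t=g(h)$ and note that
$L(g(h))=2A(y,h)$, and that $f(g(h))=h$ whenever $g'(h)>0$. Using \eqref{Eqn:Z} and
\eqref{Eqn:gConvex} we conclude that \eqref{Eqn:Fub} is at most
\begin{align*}
\int_0^{\bar h}2A\,g'(h)\,Z(h)\dd h\leq\int_0^{\bar h}2A\,\big(g(H(h))-g(h)\big)\dd h
=r_0\int_0^1\big(g(h_1)-g(h_0)\big)\dd\si\,.
\end{align*}
This proves \eqref{Eqn:Slice}. We integrate with respect to $\Ga\dd m=\rho\dd y$ and use the
second identity in \eqref{Eqn:Hor} to get
\begin{align}\label{Eqn:Local}
\int\big(\Phi(\om_1)-\Phi(\om_0)\big)\dd X\geq-\Ga\int_\square p\,\alpha-\int_IP\,\eta\dd y\,.
\end{align}

\step{Conclusion}
The sum of \eqref{Eqn:Back}, \eqref{Eqn:Inter}, and \eqref{Eqn:Local} is
\begin{align*}
\calE(\om_1)-\calE(\om_0)\geq\int_I(N+B-P)\,\eta\dd y=0\,.
\end{align*}
Suppose that equality holds. Then \eqref{Eqn:Back0} is an equality, and the strict convexity of
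$q$ gives $Y_1=Y_0$, so $\eta=0$ and $\lambda=0$. Moreover, \eqref{Eqn:Pair} is an equality almost
everywhere, and Proposition \ref{Prop:Convex} implies $\alpha=0$. Hence $\om_1=\om_0$.
\end{proof}

\section{Existence, uniqueness, and stability}\label{sect:ex}

Both the existence and the stability follow from one compactness statement. It does not require
log-concavity, and this will be useful in the appendix.

\begin{lemma}[compactness of minimizing sequences]\label{Lem:Comp}
Let $f\not\equiv0$ be nonnegative, nondecreasing, and left-continuous, and suppose that
\eqref{Eqn:Exp} holds for some $\beta$ with $4\pi<\beta\Ga<8\pi$. Then
$e_\Ga:=\inf_{\calV_\Ga}\calE$ is finite. If $\om_n\in\calV$ satisfy $\int\om_n\to\Ga$ and
$\limsup\calE(\om_n)\leq e_\Ga$, then a subsequence converges in $L^1(\R^2)$ after horizontal
translations. The limit minimizes $\calE$ in $\calV_\Ga$ and solves \eqref{Eqn:Steady}.
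\end{lemma}

\begin{proof}
\step{Coercivity}
Small multiples of indicator functions show $e_\Ga<\infty$. For $\om\in\calU$ with circulation
$\tilde\Ga$ close to $\Ga$ we write
\begin{align*}
S(\om):=\int\om\log_+\om\,,\qquad\Lambda(\om):=\int\om\log_+|x|\,,\qquad Q(\om):=\int q\,\om\,.
\end{align*}
Let $\mu>1$ and $0<\nu<2$. We use \eqref{Eqn:Exp}, the second inequality in \eqref{Eqn:Young}
with $z=\mu\log_+|x|+\frac12\beta q$, and the first one on a unit disc with
$z=\nu\log_-|X-\hat X|$. This gives
\begin{align}\label{Eqn:Coer}
\int\Phi(\om)\geq\frac{S}\beta-\frac{\mu\Lambda}\beta-\frac Q2-C\,,\qquad
\sup_X\int\log_-|X-\hat X|\,\om(\hat X)\dd\hat X\leq\frac S\nu+C\,,
\end{align}
and the second bound does not use any symmetry. Since the integral of $\log_+|x-\hat x|$ over
$x\in[-a,a]$ is minimal for $\hat x=0$, we also have
$\iint\log_+|X-\hat X|\,\om\,\hat\om\geq\tilde\Ga\Lambda$. Altogether,
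\begin{align*}
\calE(\om)\geq\Big(\frac1\beta-\frac{\tilde\Ga}{4\pi\nu}\Big)S
+\Big(\frac{\tilde\Ga}{4\pi}-\frac\mu\beta\Big)\Lambda+\frac Q2-C\,,
\end{align*}
and both brackets are positive if $\mu$, $\nu$, $\tilde\Ga$ are close to $1$, $2$, $\Ga$. In view
of Lemma \ref{Lem:Steiner} we obtain $e_\Ga>-\infty$ and, for large $n$, uniform bounds for
$S(\om_n)$, $Q(\om_n)$, and $\Lambda(\om_n^\sharp)$.

By \eqref{Eqn:Coer}, the integrals $\int\Phi(\om_n)=\int\Phi(\om_n^\sharp)$ are bounded below and
$\iint\log_-|X-\hat X|\,\om_n\hat\om_n$ is bounded. Hence $\iint\log_+|X-\hat X|\,\om_n\hat\om_n$
is bounded as well, and after horizontal translations so is $\Lambda(\om_n)$. By the
Dunford--Pettis theorem we can assume $\om_n\rightharpoonup\om$ in $L^1(\R^2)$.

\step{Improved sequence}
The sequence $(\om_n)$ is tight and we have $2/\beta<\Ga/(2\pi)$. The bounds of the first step
therefore imply for $\psi_n:=G\ast\om_n$ that
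\begin{align*}
-C\big(1+\log_+|X|\big)\leq\psi_n(X)\leq C-\frac2\beta\log_+|X|\,.
\end{align*}
The monotone function $k\mapsto\int f(\psi_n-q-k)\dd X$ is thus finite, and it tends to $\infty$
as $k\to-\infty$ and to $0$ as $k\to\infty$, uniformly in $n$. Consequently there exist bounded
constants $k_n$ and functions $\tilde\om_n$ such that
\begin{align*}
\Psi_n:=\psi_n-q-k_n\,,\qquad f(\Psi_n)\leq\tilde\om_n\leq f(\Psi_n+0)\,,\qquad
\int\tilde\om_n=\int\om_n\,,
\end{align*}
and we have $\tilde\om_n\leq\bar\om:=C(1+|X|)^{-2}e^{-\beta q}\in\calV$. Using
$\Phi(\tilde\om_n)+F(\Psi_n)=\Psi_n\tilde\om_n$ we compute
\begin{align}\label{Eqn:Gain}
\calE(\om_n)-\calE(\tilde\om_n)=\int\big(\Phi(\om_n)+F(\Psi_n)-\Psi_n\om_n\big)\dd X
+\frac12\|\om_n-\tilde\om_n\|_{\dot H^{-1}}^2\,,
\end{align}
where the quadratic term has been identified by means of \eqref{Eqn:Frullani} and Plancherel's
theorem. The integrand in \eqref{Eqn:Gain} is nonnegative by the definition of $\Phi$.

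The set $\{0\leq w\leq\bar\om\}$ is weakly compact in $L^1$. On this set $\calH$ is weakly
sequentially continuous, because $q\bar\om$ and $G(X-\hat X)\,\bar\om(X)\,\bar\om(\hat X)$ are
integrable. Moreover, $\int\Phi(w)$ is weakly lower semicontinuous there, because $\Phi$ is convex
and lower semicontinuous with $\Phi(w)\geq-C\bar\om^{3/4}\in L^1$. Along a subsequence we hence
have $\tilde\om_n\rightharpoonup\tilde\om\in\calV_\Ga$ and
\begin{align*}
e_\Ga\leq\calE(\tilde\om)\leq\liminf\calE(\tilde\om_n)\leq\limsup\calE(\om_n)\leq e_\Ga\,.
\end{align*}
Both terms on the right-hand side of \eqref{Eqn:Gain} thus tend to zero, and $\om=\tilde\om$ is a
minimizer.

\step{Strong convergence}
The functions $\Psi_n$ are bounded in $W^{1,1}_{\rm loc}$, and $\nabla\psi_n\to\nabla G\ast\om$
holds in the sense of distributions. After passing to a subsequence, we therefore have
$\Psi_n\to\Psi=G\ast\om-q-k$ almost everywhere for some constant $k$, and the integrand in
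\eqref{Eqn:Gain} tends to zero almost everywhere. By Lemma \ref{Lem:Steiner} and
\eqref{Eqn:Mono}, each level set of $\Psi$ is a null set. Hence $f$ is continuous at
$t:=\Psi(X)$ for almost all $X$. For such $X$ and $\delta>0$, the inequality
$\Phi(\om_n)\geq(t\pm\delta)\,\om_n-F(t\pm\delta)$ gives
\begin{align*}
(t\pm\delta-\Psi_n)\,\om_n\leq F(t\pm\delta)-F(\Psi_n)+o(1)\,.
\end{align*}
Letting first $n\to\infty$ and then $\delta\to0$ we find $\om_n(X)\to f(t)$. Vitali's theorem now
yields $\om=f(\Psi)$ and the convergence in $L^1$.
\end{proof}

\begin{proposition}[existence and uniqueness]\label{Prop:ExUni}
The first two assertions of Main Result \ref{Main} hold.
\end{proposition}

\begin{proof}
\step{Existence}
Condition \eqref{Eqn:Range} is necessary by Lemmas \ref{Lem:Sym} and \ref{Lem:Force}. If it
holds, then the interval $(4\pi/\Ga,8\pi/\Ga)$ either meets $(\beta_+,\beta_-)$ or contains the
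common value $\beta_+=\beta_-$. Lemma \ref{Lem:Comp} thus applies and provides a solution, which
by Lemma \ref{Lem:Sym} can be shifted to some $\om_\Ga\in\calU_\Ga$.

\step{Uniqueness}
Any solution has a translate $\om\in\calU_\Ga$. If $\om\neq\om_\Ga$, then Proposition
\ref{Prop:Min} gives both $\calE(\om)>\calE(\om_\Ga)$ and $\calE(\om_\Ga)>\calE(\om)$, which is
impossible. By Lemma \ref{Lem:Steiner} and Proposition \ref{Prop:Min}, the translates of
$\om_\Ga$ are the only minimizers of $\calE$ in $\calV_\Ga$. The statement on $\calH$ follows
because $\int\Phi(\om)$ is constant on each rearrangement class.
\end{proof}

We call a solution $t\mapsto\om(t)\in\calV$ to \eqref{Eqn:Euler} \emph{conservative} if it
preserves $\calH$ and the distribution function of $\om$. These are the usual invariants of
planar flows with bounded vorticity, and nothing else about the dynamics is needed.

\begin{proposition}[orbital stability]\label{Prop:Stab}
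Let $\Ga$ satisfy \eqref{Eqn:Range} and let $M\geq\|\om_\Ga\|_\infty$ be such that
$\Phi(M)<\infty$. For every $\varepsilon>0$ there exists $\delta>0$ such that each conservative
solution with
\begin{align*}
0\leq\om(0)\leq M\,,\qquad\int\big(1+\log_+|x|+q(y)\big)\,|\om(0)-\om_\Ga|\dd X<\delta
\end{align*}
satisfies $\inf_{c\in\R}\|\om(t)-\om_\Ga(\cdot-c,\cdot)\|_1<\varepsilon$ for all $t$.
\end{proposition}

\begin{proof}
Consider conservative solutions $\om_n$ whose initial data satisfy these conditions with
$\delta_n\to0$, and arbitrary times $t_n$. The weighted convergence and the uniform bound imply
$\calH(\om_n(0))\to\calH(\om_\Ga)$. On $[0,M]$, the function $\Phi$ is continuous with
$\Phi(h)\leq Ch$, so Fatou's lemma gives $\limsup\int\Phi(\om_n(0))\leq\int\Phi(\om_\Ga)$. By the
conservation laws, Lemma \ref{Lem:Comp} applies to $\om_n(t_n)$, and by Proposition
\ref{Prop:ExUni} a subsequence converges to $\om_\Ga$ after horizontal translations. The claim
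follows by contradiction.
\end{proof}

\paragraph{Comments}
The function $f$ does not appear in Kelvin's principle. Consequently, if two steady vortices in
the same background flow are rearrangements of each other and belong to possibly different
functions $f$ as in Assumption \ref{Ass}, then they agree up to a horizontal translation.

For the law $f(t)=\om_*/(1+e^{-\beta t})$ with $\beta>0$, an equilibrium exists exactly for
$\beta\Ga>4\pi$, and $-\beta\int\Phi(\om)$ is the mixing entropy, which does not depend on
$\beta$. Proposition \ref{Prop:ExUni} shows that each equilibrium is, up to translation, the only
maximizer of the entropy at its circulation and energy. These two invariants therefore determine
the vortex even if $\beta>0$ is not prescribed.

\appendix

\section{Nonuniqueness without log-concavity}

A vorticity function with two steps admits both a diffuse and a concentrated vortex.

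\begin{proposition}[two vortices with the same circulation]\label{Prop:Counter}
Let $q$ be as in Assumption \ref{Ass}. For every sufficiently large $M$ there exists $\tau>0$
such that \eqref{Eqn:Steady} with $\Ga=1$ and
$f=\mathbf{1}_{(0,\infty)}+M\,\mathbf{1}_{(\tau,\infty)}$ has two solutions in $\calV$ that are not
translates of each other.
\end{proposition}

\begin{proof}
\step{Energy bounds}
For $\tau\geq0$, the functional is finite precisely for $\om\leq M+1$ and reads
\begin{align*}
\calE_\tau(\om)=\tau\,\theta(\om)-\calH(\om)\,,\qquad\theta(\om):=\int(\om-1)_+\dd X\in[0,1]\,.
\end{align*}
Lemma \ref{Lem:Comp} applies for every $\tau\geq0$, so minimizers exist and solve
\eqref{Eqn:Steady}. Put $\kappa:=(8\pi)^{-1}\log M$. From
$\log_-|X|\leq\frac12\log M+\log_-|M^{1/2}X|$ and $\int\log_-|X|\dd X=\pi/2$ we obtain
\begin{align*}
\log_-|\cdot|\ast\min\{\om,1\}\leq\frac\pi2\,,\qquad
\log_-|\cdot|\ast(\om-1)_+\leq\frac\theta2\log M+\frac\pi2\,.
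\end{align*}
Hence $\calE_\tau\geq\tau\theta-\kappa\theta^2-C$, where $C$ does not depend on $M\geq1$ and
$\tau$. Centered circular patches of heights $1$ and $M$ show
$\min\calE_\tau\leq\min\{0,\tau-\kappa\}+C$. Every minimizer therefore satisfies
\begin{align*}
\tau\theta-\kappa\theta^2\leq\min\{0,\tau-\kappa\}+2C\leq\theta\,(\tau-\kappa)+2C\,.
\end{align*}
For $\kappa>8C$ this implies $\theta\neq\frac12$ for all $\tau$. It also implies
$\theta>\frac12$ for $\tau=0$ and $\theta<\frac12$ for $\tau=2\kappa$.

\step{Coexistence}
Consider the set of all $\tau\in[0,2\kappa]$ that admit a minimizer with $\theta\geq\frac12$, and
the analogous set for $\theta\leq\frac12$. Both are nonempty and together they cover the interval.
They are also closed. Indeed, if $\tau_n\to\tau$, then minimizers of $\calE_{\tau_n}$ form a
minimizing sequence for $\calE_\tau$, Lemma \ref{Lem:Comp} applies, and $\theta$ is continuous in
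$L^1$. The two sets thus have a common point $\tau$, which is positive. For this $\tau$ there is
one solution with $\theta>\frac12$ and another one with $\theta<\frac12$.
\end{proof}

\end{document}
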